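\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\quot}{/\!\!/}
\DeclareMathOperator{\cdiv}{cdiv}
\DeclareMathOperator{\diag}{diag}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\labelenumi{\rm(\roman{enumi})}

\begin{document}
\title[Invariants and Holomorphic Linearization]{Invariants and Holomorphic
Linearization: The Luna Quotient Is Not Enough}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an algebraic action of $O_2(\C)$ on $\C^4$ which is not
holomorphically linearizable. We also show that the Luna quotient is not the
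only obstruction to holomorphic linearization. For one representation we
classify, by a divisor, all Stein manifolds with the same Luna quotient.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the ``linearization problem'' for reductive
complex Lie groups. (See \cite{Ku}, \cite{KLS2} for surveys.) It asks whether
an action of such a group on $\C^n$ becomes linear after a change of
coordinates, which may be required to be algebraic or merely holomorphic.

The first algebraic counterexamples are due to G.~Schwarz \cite{S1}. Among them
are actions of $O_2(\C)$ on $\C^4$. Examples for many other groups followed
(\cite{Kn}, \cite{MMP}). They all come from equivariant vector bundles over
representations. By the equivariant Oka principle of P.~Heinzner and
F.~Kutzschebauch \cite{HK}, such actions are {\em holomorphically} linearizable.

The first holomorphic counterexamples were found by H.~Derksen and
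F.~Kutzschebauch \cite{DK}, using a construction of T.~Asanuma \cite{A}. Whole
families were given in \cite{KL}. These actions are built from transcendental
embeddings. This leaves a first question:

\smallskip
{\em (Q1) Is every algebraic action of a reductive group on $\C^n$
holomorphically linearizable?}
\smallskip

The examples of \cite{DK} are detected by their invariants. The categorical
quotient of an action is stratified according to the types of the closed orbits,
and in these examples the resulting ``Luna quotient'' differs from that of every
representation. This leads to a second question, studied by Kutzschebauch,
L\'arusson and Schwarz:

\smallskip
{\em (Q2) If the Luna quotient of a Stein $G$-manifold $X$ is isomorphic to that
of a representation $V$, is $X$ equivariantly biholomorphic to $V$?}
\smallskip

The answer is positive for ``large'' representations, which include most
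representations \cite{KLS1}. It is also positive if $\dim G\le1$, if
$G=SL_2(\C)$, or if the quotient has dimension at most one (see \cite{KS},
\cite{KLS2}). To our knowledge, both questions have remained open in general.

We show that both have a negative answer. A single algebraic action on $\C^4$,
given by two cubic equations in $\C^6$, serves for both (Theorem~\ref{main4}).

A similar phenomenon appears in the work of C.~Bisi and J.~Winkelmann \cite{BW} on
octonionic slice regular functions. There, two holomorphic maps may be
equivalent at every point without being holomorphically equivalent. The
invariants miss the order of contact with the fixed locus of the group. This
order is recorded by a ``central divisor'', and once the divisors agree, local
equivalences can be patched by an Oka principle.

The hypothesis of (Q2) is again a pointwise equivalence, this time between the
fibers of two quotient maps. We find that vanishing orders again carry
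additional information. For a certain five-dimensional representation they
carry all of it: the Stein $G$-manifolds with the given Luna quotient are
classified by a central divisor (Theorem~\ref{main5}).

The results are stated in \S\ref{s-main}. After some preparations in
\S\ref{s-prep}, we explain the plan in \S\ref{s-strategy} and carry it out in
the later sections.

\begin{remark}
Our manifolds are affine modifications in the sense of \cite{KZ}, as are those
of \cite{A} and \cite{DK}. They may be regarded as non-linear analogues of the
vector bundles in \cite{S1}. It is known that automorphisms of a quotient need
not lift (see \cite{S2}, \cite{KS}). The new point is to combine this local
phenomenon with a global rigidity which comes from Picard's theorem.
\end{remark}

\section{Main theorems}\label{s-main}

Throughout, $\omega=e^{2\pi i/3}$, and $\sigma$ denotes the involution which
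exchanges the indices $1$ and $2$ in all coordinates.

Let $N\subset GL_2(\C)$ be generated by $\sigma$ and the diagonal matrices. Its
subgroup generated by $\sigma$ and the matrices $\diag(t^{-1},t)$ is $O_2(\C)$.
Let $Y\subset\C^6$ be defined by
\begin{equation}\label{Y-def}
w_1+x_2w_2^2=x_1y_1,\qquad w_2+x_1w_1^2=x_2y_2 .
\end{equation}
We let $\diag(t_1,t_2)$ multiply the coordinates $x_1,x_2,w_1,w_2,y_1,y_2$ by
\[
t_1^{-2}t_2,\quad t_1t_2^{-2},\quad t_1,\quad t_2,\quad
t_1^3t_2^{-1},\quad t_1^{-1}t_2^3
\]
respectively. Together with $\sigma$ this defines an algebraic action of $N$ on
$Y$. Let $W=T_0Y$ be the tangent representation. It has coordinates
$\xi_1,\xi_2,\eta_1,\eta_2$ which transform like $x_1,x_2,y_1,y_2$.

\begin{theorem}\label{main4}
Let $N$, $Y$ and $W$ be as above.
\begin{enumerate}[label=\alph*)]
\item As an algebraic variety, $Y$ is isomorphic to $\C^4$.
\item The Luna quotients $Y\quot N$ and $W\quot N$ are isomorphic, even
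algebraically.
\item The action of $O_2(\C)$ on $Y$ is not holomorphically linearizable, and
hence neither is the action of $N$. The same holds for $Y\times\C^k$ with the
trivial action on $\C^k$.
\end{enumerate}
\end{theorem}

\begin{remark}
For (Q2) the dimension four is minimal, by the positive results quoted above.
Indeed, if a faithful representation of dimension at most three has a quotient
of dimension at least two, then its orbits, and therefore the group, have
dimension at most one. For (Q1) the dimension four is minimal among effective
actions of infinite groups, by \cite{KR}.

Our groups are infinite and not connected. We make no claim about finite or
connected groups.
\end{remark}

For the second theorem let $V=\C^5$ have coordinates $x_1,x_2,z,y_1,y_2$. The
torus $T=(\C^*)^2$ and an element $\rho$ of order three act by
\begin{align*}
(t_1,t_2)\cdot(x_1,x_2,z,y_1,y_2)&=
(t_1x_1,\,t_2x_2,\,t_1^{-1}t_2^{-1}z,\,t_1^{-2}y_1,\,t_2^{-2}y_2),\\
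\rho\cdot(x_1,x_2,z,y_1,y_2)&=(x_1,\,x_2,\,z,\,\omega y_1,\,\omega^2y_2).
\end{align*}
Then $\Gamma=\langle\rho,\sigma\rangle$ is the symmetric group on three letters.
Put $G=T\rtimes\Gamma$. We call a Stein $G$-manifold {\em admissible} if its
Luna quotient is isomorphic to that of $V$.

In \S\ref{ss-cdiv} we attach to every admissible, non-linearizable $X$ a
{\em central divisor} $\cdiv(X)$. It is an effective divisor on $\C$, possibly
zero and possibly with infinite support. It is well defined up to
{\em scaling}, i.e., up to the maps $s\mapsto cs$ with $c\in\C^*$.

\begin{theorem}\label{main5}
Every admissible $G$-manifold is biholomorphic to $\C^5$.
\begin{enumerate}[label=\alph*)]
\item Let $X$ and $X'$ be admissible and not linearizable. Then these two
conditions are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $X$ and $X'$ are equivariantly biholomorphic.
\item $\cdiv(X)$ and $\cdiv(X')$ agree up to scaling.
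\end{enumerate}
\item Every effective divisor on $\C$ is the central divisor of an admissible,
non-linearizable $G$-manifold. If its support is finite, it is realized by an
algebraic action on $\C^5$.
\end{enumerate}
\end{theorem}

Thus there are families of algebraic actions on $\C^5$, with arbitrarily many
parameters, which share one Luna quotient and are pairwise holomorphically
inequivalent.

Both theorems are proved in \S\ref{s-proof}.

\section{Preparations}\label{s-prep}

\subsection{Luna quotients}
Let a reductive group $H$ act holomorphically on a Stein manifold $X$. The
following facts are due to Snow \cite{Sn}, after Luna \cite{L}. There is a
normal Stein space $X\quot H$ whose holomorphic functions are the invariant
holomorphic functions on $X$. Every fiber of $X\to X\quot H$ contains exactly
one closed orbit, and this orbit lies in the closure of every orbit of the fiber.

\begin{definition}
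Let $Hx$ be the closed orbit over $q\in X\quot H$. The {\em label} of $q$ is the
conjugacy class of the pair formed by the isotropy group $H_x$ and its
representation $T_xX$. An {\em isomorphism of Luna quotients} is a biholomorphic
map which preserves labels.
\end{definition}

\begin{theorem}[Slice theorem]\label{slice}
Let $X,X'$ be Stein $H$-manifolds. If $q\in X\quot H$ and $q'\in X'\quot H$ have
the same label, then the preimages of suitable neighborhoods of $q$ and $q'$ are
equivariantly biholomorphic, by a map which sends the fiber over $q$ to the
fiber over $q'$.
\end{theorem}

\begin{proof}
See \cite{Sn}.
\end{proof}

Note that a linearizable action is isomorphic to its tangent representation at
any fixed point.

\subsection{Value distribution}

\begin{theorem}[Picard, Nevanlinna]\label{nev}
Let $h$ be an entire function on $\C$. If all zeroes of $h$ and of $h-1$ have
multiplicity at least three (in particular, if there are none), then $h$ is
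constant.
\end{theorem}

\begin{proof}
Otherwise $\Theta(0)+\Theta(1)+\Theta(\infty)\ge\frac23+\frac23+1>2$, contrary
to the defect relation (\cite{H}, Chapter~2).
\end{proof}

\subsection{The space $P$}
Let $P=\C^3$ have coordinates $u,v_1,v_2$. We let $G$ act on $P$ through
$\Gamma$, with $\rho(u,v_1,v_2)=(u,\omega v_1,\omega^2v_2)$. The three
involutions of $\Gamma$ are reflections. Their fixed planes are the zero sets of
\[
\ell_\nu=v_1-\omega^\nu v_2\qquad(\nu=0,1,2).
\]
We put
\[
S_i=\{u=v_i=0\},\qquad S=S_1\cup S_2 .
\]
The group $\Gamma$ acts freely on $S\setminus\{0\}$. Finally, $T_1$ and $T_2$
denote the two factors of $T$.

\section{Strategy}\label{s-strategy}

Both theorems rest on the following contrast.

\begin{center}
\fbox{\begin{minipage}{11truecm}\em
The reflection representation of $\Gamma$ has many equivariant automorphisms
near the origin, for example $(v_1,v_2)\mapsto(v_1+v_2^2,v_2+v_1^2)$. But a
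global equivariant automorphism preserves every line through the origin.
\end{minipage}}
\end{center}

We start with a representation in which two hypersurfaces $\{x_i=0\}$ are
contracted by the quotient map. We remove them and glue them back with the help
of a local automorphism. The Luna quotient does not notice this. Moreover, the
manifold is still an affine space, because the two hypersurfaces can be
untwisted one after the other if we give up the symmetry $\sigma$
(Lemma~\ref{affine}).

However, vanishing orders along these hypersurfaces do change. By the global
rigidity, they are invariants of the action. For Theorem~\ref{main4} it suffices
to compute one such order (Lemma~\ref{mult}).

The statement of Theorem~\ref{main5} follows the pattern of \cite{BW}. The local models
(\S\ref{s-local}) determine a holomorphic map $a:\C\to\P^1$, from which the
manifold can be recovered (Proposition~\ref{normal}). Automorphisms of the
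quotient change $a$ by a scaling and by a holomorphic family of M\"obius
transformations fixing $0$. The central divisor is the order of contact of $a$
with this fixed point. In \S\ref{s-sections} we show that two maps with the same
divisor are related by such a family.

\section{Twisted affine spaces}

\subsection{Global coordinates}

\begin{lemma}\label{affine}
Let $f(x,z,w)$ be an entire function on $\C\times\C^r\times\C$, where $r\ge0$.
Let $X\subset\C^{6+r}$ be defined by
\[
w_1+x_2f(x_2,z,w_2)=x_1y_1,\qquad w_2+x_1f(x_1,z,w_1)=x_2y_2 .
\]
Then there is a holomorphic function $y_2'$ on $X$ with
\begin{equation}\label{y-prime}
w_2+x_1f(x_1,z,x_1y_1)=x_2y_2'
\end{equation}
such that $(x_1,x_2,z,y_1,y_2'):X\to\C^{4+r}$ is biholomorphic. If $f$ is a
polynomial, this is an isomorphism of algebraic varieties.
\end{lemma}

\begin{proof}
There is an entire function $g(x_1,x_2,z,w_1,w_2)$, which is a polynomial if $f$
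is one, such that
\[
f\bigl(x_1,z,w_1+x_2f(x_2,z,w_2)\bigr)-f(x_1,z,w_1)=x_2g .
\]
Replacing $y_2$ by $y_2'=y_2+x_1g$ is a change of coordinates on $\C^{6+r}$. In
the presence of the first equation of $X$, the second one is equivalent to
\eqref{y-prime}. Now \eqref{y-prime} expresses $w_2$ in terms of
$x_1,x_2,z,y_1,y_2'$, and then the first equation does the same for $w_1$. Hence
$X$ is a graph over $\C^{4+r}$.
\end{proof}

\begin{example}
For $r=0$ and $f=w^2$ we obtain $Y$. The parametrization is
\begin{gather*}
w_2=x_2y_2'-x_1^3y_1^2,\qquad w_1=x_1y_1-x_2w_2^2,\\
y_2=y_2'-x_1w_2^2(x_1y_1+w_1).
\end{gather*}
\end{example}

From now on a star, as in $Y^*$, denotes the dense open subset $\{x_1x_2\ne0\}$.

\subsection{The quotient of $Y$}

\begin{proposition}\label{quot-Y}
The Luna quotients $Y\quot N$ and $W\quot N$ are algebraically isomorphic.
\end{proposition}

\begin{proof}
On $W$ put $x_i=\xi_i$ and $w_i=\xi_i\eta_i$. The functions $(x_1,x_2,w_1,w_2)$
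identify both $Y^*$ and $W^*$ with $(\C^*)^2\times\C^2$, and the two actions of
$N$ correspond.

The group $N$ is transitive on the factor $(\C^*)^2$. The isotropy group of
$(1,1)$ is generated by $\sigma$ and $\diag(\omega,\omega^2)$. Its invariants on
$\C^2$ are the functions of $w_1w_2$ and $w_1^3+w_2^3$. These two extend to the
$N$-invariant polynomials
\[
p_1=x_1x_2w_1w_2,\qquad p_2=x_1x_2(x_1w_1^3+x_2w_2^3)
\]
on $Y$ and on $W$. By density, $(p_1,p_2)$ is the quotient map in both cases.

The fibers over $\C^2\setminus\{0\}$ lie in $Y^*\simeq W^*$, so the labels agree
there. Over $0$ the closed orbit is the origin, and the label is $(N,W)$ in both
cases.
\end{proof}

\subsection{The manifolds $X_a$}
For an entire function $a$ on $\C$ let $X_a\subset\C^7$ be the manifold of
Lemma~\ref{affine} with
\[
r=1,\qquad f(x,z,w)=zx^2w^2a(x^3w^3).
\]
We let $G$ act on $x_i,z,y_i$ as in $V$, and on $w_i$ as on $x_iy_i$. Define
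$\pi_a:X_a\to P$ by
\[
u=x_1x_2z,\qquad v_1=x_1w_1,\qquad v_2=x_2w_2 .
\]
Multiplied by $x_1$ resp.~$x_2$, the equations of $X_a$ read
\begin{equation}\label{Xa}
v_1+uv_2^2a(v_2^3)=x_1^2y_1,\qquad v_2+uv_1^2a(v_1^3)=x_2^2y_2 .
\end{equation}
We see that $X_a$ is $G$-stable, that $\pi_a$ is equivariant, and that
$X_0\simeq V$.

\begin{definition}
A {\em marking} of an admissible $G$-manifold $X$ is an equivariant holomorphic
map $\pi:X\to P$ which induces an isomorphism $X\quot T\simeq P$ and maps the
fixed point set $X^{T_1}$ onto $S_1$.
\end{definition}

\begin{proposition}\label{quot-X}
$X_a$ is admissible, and $\pi_a$ is a marking.
\end{proposition}

\begin{proof}
The map $(x_1,x_2,\pi_a)$ identifies $X_a^*$ with $T\times P$, and the resulting
$G$-action does not depend on $a$. By density, $X_a\quot T=P$ and
$X_a\quot G=P/\Gamma$. The fibers over $P\setminus S$ lie in $X_a^*$, so their
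labels do not depend on $a$.

The set $X_a^{T_1}$ is given by $x_1=z=w_1=y_1=0$ and $w_2=x_2y_2$. It maps onto
$S_1$. Its fiber over $(0,0,c)$ with $c\ne0$ is the closed $T$-orbit
$\{x_2^2y_2=c\}$, whose isotropy group in $G$ is $T_1$. By \eqref{y-prime},
$y_2'$ has the same $T$-weight as $y_2$. So $T$ acts linearly in the coordinates
of Lemma~\ref{affine}, and the weights of $T_1$ on the tangent space are
$1,0,-1,-2,0$ for every $a$.

Over $0$ the closed orbit is the origin, with tangent representation $V$.
\end{proof}

\section{Local equivalence}\label{s-local}

\begin{lemma}\label{marking}
Every admissible $G$-manifold $X$ has a marking.
\end{lemma}

\begin{proof}
Identify the Luna quotient of $X$ with $Q=P/\Gamma$. Since $Q$ is connected and
$G$ has a fixed point, $X$ is connected. Put $P'=X\quot T$, so that
$P'/\Gamma=Q$. By Theorem~\ref{slice}, $P'$ is smooth, and points of $P$ and
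$P'$ over the same point of $Q$ have conjugate isotropy groups in $\Gamma$.

Remove the image of the line $\{v_1=v_2=0\}$ from $Q$. Over the complement, $P$
and $P'$ restrict to connected six-sheeted coverings $P_\circ$ and $P'_\circ$.
Both are branched with index two along the same smooth hypersurface. Hence their
normalized fiber product is unramified over $P_\circ$. Since $P_\circ$ is simply
connected, we obtain a map $P_\circ\to P'_\circ$ over $Q$. It has degree one,
and by normality it extends to an isomorphism $P\simeq P'$. This isomorphism is
equivariant up to an automorphism of $\Gamma$. Every such automorphism is inner,
so we can make it equivariant.

Let $\pi:X\to P$ be the resulting map. By Theorem~\ref{slice},
$\pi(X^{T_1})$ and $\pi(X^{T_2})$ are closed smooth curves with union $S$. As in
$V$, the element $\rho$ acts on the tangent line of $\pi(X^{T_1})$ at $0$ by
$\omega^2$. Therefore this curve is $S_1$.
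\end{proof}

Let $(X,\pi)$ be marked and let $q\in P$. With respect to $T$, the point $q$ has
the same label for $X$ and for $V$. By Theorem~\ref{slice} there is a
$T$-equivariant biholomorphic map
\[
\pi^{-1}(U)\to\pi_0^{-1}(U')\subset V,
\]
where $U$ and $U'$ are neighborhoods of $q$. For $q=0$ we take it to be
$G$-equivariant. We call it a {\em local model}. The induced map $U\to U'$ fixes
$q$ and respects $S_1$ and $S_2$, but it need not be the identity.

\begin{lemma}\label{x-i}
Let $(X,\pi)$ be marked. There are $\rho$-invariant holomorphic functions $x_1$
and $x_2=x_1\circ\sigma$ on $X$ with the following properties.
\begin{enumerate}
\item In every local model, $x_i$ is the coordinate $x_i$ of $V$ multiplied by a
nowhere vanishing $T$-invariant function.
\item The map $(x_1,x_2,\pi):X^*\to T\times P$ is biholomorphic.
\item The form
\[
\theta=(x_1x_2)^{-3}\,dx_1\wedge dx_2\wedge\pi^*(du\wedge dv_1\wedge dv_2)
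\]
is holomorphic and nowhere zero on $X$.
\end{enumerate}
On $X_a$ one may take the coordinate functions $x_1,x_2$.
\end{lemma}

\begin{proof}
For an open set $U\subset P$ let $\mathcal L(U)$ be the space of holomorphic
functions $g$ on $\pi^{-1}(U)$ with $g(t\cdot x)=t_1g(x)$. On $X_a$, and in
particular on $V$, we have $\mathcal L=\cO_P\cdot x_1$, because
$X_a^*=T\times P$ is dense. By the local models, $\mathcal L$ is a line bundle
on $P$ for every $X$, and $\rho$ acts trivially on its fiber at $0$.

Line bundles on $\C^3$ are trivial. Let $g$ be a generator. Then $\rho^*g=e^hg$
with $h(0)=0$, and $\rho^3=1$ gives $h+\rho^*h+(\rho^2)^*h=0$. It follows that
\[
x_1=g\cdot\exp\left(\tfrac13(2h+\rho^*h)\right)
\]
is a $\rho$-invariant generator. This proves $(i)$.

Properties $(ii)$ and $(iii)$ are local over $P$. They are not affected by
changing coordinates on $P$ or by multiplying $x_i$ with units from $P$. So it
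suffices to check them on $V$. There $u=x_1x_2z$ and $v_i=x_i^2y_i$, so $(ii)$
is clear and
$\theta=dx_1\wedge dx_2\wedge dz\wedge dy_1\wedge dy_2$.
\end{proof}

\section{Automorphisms of the quotient}

\begin{proposition}\label{rigid}
Every $\Gamma$-equivariant biholomorphic map $\phi:P\to P$ has the form
\[
\phi=(\phi_0,\lambda v_1,\lambda v_2)
\]
with a nowhere vanishing holomorphic function $\lambda$ on $P$.
\end{proposition}

\begin{proof}
The map $\phi$ preserves the fixed plane of each reflection. Hence
$\ell_\nu\circ\phi=\lambda_\nu\ell_\nu$ with nowhere vanishing functions
$\lambda_\nu$. The relation $\sum_\nu\omega^\nu\ell_\nu=0$ gives
\begin{equation}\label{units}
\sum_\nu\omega^\nu\lambda_\nu\ell_\nu=0 .
\end{equation}
Let $e\in\C^2$ be a vector with $\ell_\nu(e)\ne0$ for all $\nu$. On the plane
$\C\times\C e$ we obtain $\sum_\nu\omega^\nu\ell_\nu(e)\lambda_\nu=0$. This is a
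sum of three nowhere vanishing entire functions. By Picard's theorem their
ratios are constant on the plane.

All these planes contain the origin, and their union is dense. So the ratios
$\lambda_\nu/\lambda_0$ are constant on $P$. Up to a factor there is only one
linear relation among the $\ell_\nu$. Thus \eqref{units} implies
$\lambda_0=\lambda_1=\lambda_2$.
\end{proof}

\section{Vanishing orders}

\subsection{A pencil on $Y$}
Fix $k\ge0$. On $Y\times\C^k$ consider
\[
\alpha_i=x_iw_i^3,\qquad \Omega=\{\alpha_1\ne\alpha_2\},\qquad
j=\frac{\alpha_1}{\alpha_1-\alpha_2}:\Omega\to\C .
\]

\begin{lemma}\label{mult}
\begin{enumerate}
\item The set $\{\alpha_1=\alpha_2=0\}$ contains no hypersurface.
\item For $c\ne0,1$ the fiber $j^{-1}(c)$ is isomorphic to
$(\C^*)^3\times\C^k$, and $j$ is submersive along it.
\item The map $j$ is surjective, and every component of a fiber has multiplicity
$1$ or $3$.
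\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{affine}, $x_1$ is a coordinate, so $\{x_1=0\}$ is reduced and
irreducible. On this hypersurface $x_2$ and $y_2$ are independent, and
\eqref{Y-def} gives
\[
w_2=x_2y_2,\qquad w_1=-x_2^3y_2^2 .
\]
Hence $\alpha_1$ vanishes along $\{x_1=0\}$ to order exactly one, and $\alpha_2$
does not vanish identically there. The same holds with the indices exchanged. On
$Y^*$ the functions $x_1,x_2,w_1,w_2$ are coordinates, and $\alpha_i$ vanishes
only along $\{w_i=0\}$, to order three. This proves $(i)$, and also $(iii)$ for
the fibers over $0$ and $1$.

For $c\ne0,1$ the fiber is given by $x_2w_1w_2\ne0$ and
$x_1=\frac{c}{c-1}x_2w_2^3w_1^{-3}$, and $\partial j/\partial x_1\ne0$ on it.
\end{proof}

\subsection{Central divisors}\label{ss-cdiv}
Let $(X,\pi)$ be marked, with $x_1$ as in Lemma~\ref{x-i}. Let
$\mathcal J\subset\cO_P$ be the sheaf of functions $g$ for which $g\circ\pi$ is
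divisible by $x_1^2$. It does not depend on the choice of $x_1$.

On $V$ we have
\[
g\circ\pi_0\equiv g(0,0,v_2)+x_1x_2z\,\frac{\partial g}{\partial u}(0,0,v_2)
\pmod{x_1^2},
\]
so that $\mathcal J=(v_1,u^2)$. Therefore, by the local models, for every $X$
there is a holomorphic line subbundle $\Lambda$ of the conormal bundle of $S_1$
such that
\begin{equation}\label{J}
\mathcal J=\{g:\ g=0\text{ and }dg\in\Lambda\text{ along }S_1\}.
\end{equation}
This subbundle is $\rho$-invariant. As in $V$, the map $\rho^*$ acts on its
fiber at $0$ by $\omega$. Hence this fiber is $\C\,dv_1$.

It follows that $\Lambda$ is generically spanned by $dv_1+m(v_2)\,du$, where $m$
is a meromorphic function on $\C$ with $m(0)=0$. Invariance under $\rho$ means
$m(\omega^2v_2)=\omega\,m(v_2)$. Thus
\[
m(v_2)=v_2^2\,a(v_2^3)
\]
for a meromorphic function $a$ on $\C$ which is holomorphic at $0$.

\begin{definition}
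We call $a$ the {\em slope} of $(X,\pi)$. If $a\not\equiv0$, the
{\em central divisor} $\cdiv(X,\pi)$ is the divisor of zeroes of $a$.
\end{definition}

By \eqref{Xa}, the slope of $(X_a,\pi_a)$ is $a$.

\begin{proposition}\label{invariance}
Let $\pi,\pi'$ be two markings of $X$. Then either both slopes vanish
identically, or neither does and the central divisors agree up to scaling.
\end{proposition}

\begin{proof}
We have $\pi'=\phi\circ\pi$ for a $\Gamma$-equivariant automorphism $\phi$ of
$P$ which preserves $S_1$. Write $\phi=(\phi_0,\lambda v_1,\lambda v_2)$ as in
Proposition~\ref{rigid}. The restriction of $\phi$ to $S_1\simeq\C$ is an
automorphism fixing $0$, so $\lambda$ equals a constant $c$ on $S_1$. Along
$S_1$ we get
\[
\phi^*dv_1=c\,dv_1,\qquad \phi^*du=A\,du+B\,dv_1
\]
with entire functions $A,B$ of $v_2$, and $A$ has no zeroes. Since
$\Lambda=\phi^*\Lambda'$, it follows that
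\begin{equation}\label{moebius}
m(v_2)=\frac{A(v_2)\,m'(cv_2)}{c+B(v_2)\,m'(cv_2)} ,
\end{equation}
where $m'$ is the function belonging to $\pi'$. So $m(v_2)$ and $m'(cv_2)$ have
the same zeroes, with the same multiplicities.
\end{proof}

We may therefore write $\cdiv(X)$ for the central divisor up to scaling.

\subsection{Recovering the manifold}

\begin{proposition}\label{normal}
If the slope $a$ of $(X,\pi)$ is an entire function, then $X$ is equivariantly
biholomorphic to $X_a$.
\end{proposition}

\begin{proof}
We regard $u,v_1,v_2$ as functions on $X$. By the local models, the divisors
$\{x_i=0\}$ are reduced, have no common component, and are mapped into $S_i$.
Hence
\[
z=\frac{u}{x_1x_2},\qquad w_1=\frac{v_1}{x_1},\qquad w_2=\frac{v_2}{x_2}
\]
are holomorphic. By \eqref{J}, so are
\[
y_1=\frac{v_1+uv_2^2a(v_2^3)}{x_1^2},\qquad y_2=y_1\circ\sigma .
\]
Together with $x_1,x_2$ these functions define an equivariant holomorphic map
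$\Phi:X\to X_a$ with $\pi_a\circ\Phi=\pi$.

The map $\Phi$ pulls back the form $\theta$ of $X_a$ to the form $\theta$ of
$X$. By Lemma~\ref{x-i} it is therefore locally biholomorphic. By the same lemma
it maps $X^*=\Phi^{-1}(X_a^*)$ bijectively onto the dense set $X_a^*$. Hence
$\Phi$ is injective.

Its image is open and $T$-stable. For surjectivity it is thus enough that the
image contains every closed $T$-orbit. The orbits over $P\setminus S$ lie in
$X_a^*$. Over a point of $S_i\setminus\{0\}$ the manifold $X$ has a $T_i$-fixed
point, and the $T_i$-fixed points of $X_a$ over this point form the closed orbit
(see the proof of Proposition~\ref{quot-X}). Finally, the $T$-fixed point of $X$
is mapped to the origin.
\end{proof}

\section{Existence of holomorphic sections}\label{s-sections}

The next statement plays the role of the implication from equal invariants to
holomorphic equivalence in \cite{BW}, Theorem~2.1. As there, we first divide out
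the common divisor and then patch local solutions. Our group is solvable, so the
Oka principle is needed only in its classical form, namely the theorems of
Weierstrass and Mittag-Leffler.

\begin{proposition}\label{section}
Let $a,b$ be meromorphic functions on $\C$, holomorphic at $0$ and not
identically zero. Assume that they have the same divisor of zeroes. Then there
are entire functions $h$ and $g$ such that
\[
a(s)=\frac{e^{h(s)}\,b(s)}{1+s\,g(s)\,b(s)} .
\]
\end{proposition}

\begin{proof}
Choose an entire function $n$ with the given divisor. Then $a=n/d_a$ and
$b=n/d_b$, where $d_a,d_b$ are entire and do not vanish at any zero of
$s\,n(s)$. The desired identity becomes
\[
e^hd_a-d_b=s\,n\,g .
\]
Near each zero of $s\,n$ it is solved by $g=0$ and a branch of
$h=\log(d_b/d_a)$. Choose an entire function $h$ which, at each of these zeroes,
is congruent to this branch modulo $s\,n$. Then $g=(e^hd_a-d_b)/(s\,n)$ is
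entire.
\end{proof}

\begin{corollary}\label{complete}
Let $(X,\pi)$ be marked, with slope $a\not\equiv0$. Let $b\not\equiv0$ be an
entire function whose divisor agrees with $\cdiv(X,\pi)$ up to scaling. Then $X$
is equivariantly biholomorphic to $X_b$.
\end{corollary}

\begin{proof}
By \eqref{moebius}, composing $\pi$ with $(u,cv_1,cv_2)$ scales the central
divisor by $c^3$. So we may assume that the two divisors are equal. Take $h,g$
from Proposition~\ref{section}, put $s=v_1^3+v_2^3$, and define
\[
\phi(u,v_1,v_2)=\bigl(e^{h(s)}u+g(s)v_1v_2,\ v_1,\ v_2\bigr).
\]
This is a $\Gamma$-equivariant automorphism of $P$ which preserves $S_1$. In
\eqref{moebius} we have $c=1$, $A=e^{h(v_2^3)}$ and $B=v_2g(v_2^3)$. Hence the
slope $a'$ of the marking $\phi\circ\pi$ satisfies
\[
a=\frac{e^ha'}{1+s\,g\,a'} .
\]
M\"obius transformations are injective, so $a'=b$. Now
Proposition~\ref{normal} applies.
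\end{proof}

\section{Proof of the Main Theorems}\label{s-proof}

\begin{proof}[Proof of Theorem~\ref{main4}]
Part $a)$ follows from Lemma~\ref{affine}, and part $b)$ isProposition~\ref{quot-Y}.

For $c)$ assume that the action of $O_2(\C)$ on $Y\times\C^k$ is holomorphically
linearizable. Then $Y\times\C^k$ is $O_2(\C)$-equivariantly biholomorphic to
$W\times\C^k$. We thus regard $\xi_1,\xi_2,\eta_1,\eta_2$ as part of a global
holomorphic coordinate system on $Y\times\C^k$. The element $\diag(t^{-1},t)$
multiplies $x_1$ and $\xi_1$ by $t^3$, $w_1$ by $t^{-1}$, and $\eta_1$ by
$t^{-4}$. It multiplies the functions with index $2$ by the inverse factors. Put
\[
\beta_i=\xi_i^4\eta_i^3 .
\]

First, we locate the fixed points of the reflections. Let $Z$ be the closure of
the set of all points fixed by some element of $O_2(\C)\setminus SO_2(\C)$. We
claim that
\begin{equation}\label{Z}
\{\alpha_1=\alpha_2\}=Z=\{\beta_1=\beta_2\}.
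\end{equation}
The functions $\alpha_i$ and $\beta_i$ are $SO_2(\C)$-invariant, and $\sigma$
exchanges their indices. So $Z$ is contained in both hypersurfaces.

Conversely, a point with $\alpha_1=\alpha_2\ne0$ is moved to a fixed point of
$\sigma$ by $\diag(t^{-1},t)$, where $t^2=w_1/w_2$. For a point with
$\beta_1=\beta_2\ne0$ the same holds with $t^2=\xi_1\eta_1/(\xi_2\eta_2)$. These
points are dense in the respective hypersurfaces, by Lemma~\ref{mult}~$(i)$ and
because $\beta_1,\beta_2$ have no common factor. This proves \eqref{Z}.

Second, we compare the two pencils. By \eqref{Z}, the functions
\[
h=\frac{\beta_1}{\beta_1-\beta_2},\qquad h-1=\frac{\beta_2}{\beta_1-\beta_2}
\]
are holomorphic on $\Omega$. Along any holomorphic map $\C\to\Omega$, all their
zeroes have multiplicity at least three. By Theorem~\ref{nev}, $h$ is constant
along every such map. By Lemma~\ref{mult}~$(ii)$, it is therefore constant on
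$j^{-1}(c)$ for each $c\ne0,1$. So $h=R\circ j$ on the union of these fibers,
where $R$ is holomorphic on $\C\setminus\{0,1\}$.

The map $j$ is open and surjective, and $h$ is locally bounded. Hence $R$ is
bounded near $0$ and $1$ and extends to a non-constant entire function. By
continuity,
\[
h=R\circ j\quad\text{on }\Omega .
\]

Third, we compare vanishing orders. Choose a point $o$ with $\xi_1=\eta_1=0$ and
$\xi_2\eta_2\ne0$. By \eqref{Z} it lies in $\Omega$. Let $c=j(o)$, and let
$\mu\ge1$ be the vanishing order of $R$ at $c$. Near $o$ we have
\[
\xi_1^4\eta_1^3=(\text{unit})\cdot(j-c)^\mu .
\]
Thus $\mu$ divides both $4$ and $3$, so $\mu=1$. Consequently the fiber
$j^{-1}(c)$ has a component of multiplicity $4$. This contradicts
Lemma~\ref{mult}~$(iii)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main5}]
Let $X$ be admissible. Choose a marking (Lemma~\ref{marking}) and let $a$ be its
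slope.

If $a\equiv0$, then $X\simeq X_0\simeq V$ by Proposition~\ref{normal}.
Conversely, if $X$ is linearizable, then it is isomorphic to its tangent
representation $V$ at the fixed point, and $a\equiv0$ by
Proposition~\ref{invariance}. So $\cdiv(X)$ is defined precisely when $X$ is not
linearizable.

If $a\not\equiv0$, choose an entire function $b$ with divisor $\cdiv(X)$. Then
$X\simeq X_b$ by Corollary~\ref{complete}. In both cases $X$ is biholomorphic to
$\C^5$ by Lemma~\ref{affine}.

In part $a)$, the implication $(i)\implies(ii)$ follows from
Proposition~\ref{invariance}, since an equivariant biholomorphic map transports
markings and their slopes.

$(ii)\implies(i)$: By Corollary~\ref{complete}, $X$ and $X'$ are equivariantly
biholomorphic to the same manifold $X_b$.

For part $b)$, choose an entire function $b\not\equiv0$ with the given divisor.
Then $X_b$ is admissible by Proposition~\ref{quot-X}, and its slope is $b$. If
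the divisor has finite support, we take for $b$ a polynomial. In that case $X_b$
is an affine $G$-variety which is isomorphic to $\C^5$ by Lemma~\ref{affine}.
\end{proof}

\begin{thebibliography}{MMP}

\bibitem[A]{A} T.~Asanuma, {\em Non-linearizable algebraic $k^*$-actions on
affine spaces}, Invent. Math. 138 (1999), 281--306.

\bibitem[BW]{BW} C.~Bisi, J.~Winkelmann, {\em Invariants and automorphisms for
slice regular functions: the octonionic case}, arXiv preprint, November 2024.

\bibitem[DK]{DK} H.~Derksen, F.~Kutzschebauch, {\em Nonlinearizable holomorphic
group actions}, Math. Ann. 311 (1998), 41--53.

\bibitem[H]{H} W.~K.~Hayman, {\em Meromorphic functions}, Clarendon Press,
Oxford, 1964.

\bibitem[HK]{HK} P.~Heinzner, F.~Kutzschebauch, {\em An equivariant version of
Grauert's Oka principle}, Invent. Math. 119 (1995), 317--346.

\bibitem[KZ]{KZ} S.~Kaliman, M.~Zaidenberg, {\em Affine modifications and affine
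hypersurfaces with a very transitive automorphism group}, Transform. Groups 4
(1999), 53--95.

\bibitem[Kn]{Kn} F.~Knop, {\em Nichtlinearisierbare Operationen halbeinfacher
Gruppen auf affinen R\"aumen}, Invent. Math. 105 (1991), 217--220.

\bibitem[KR]{KR} H.~Kraft, P.~Russell, {\em Families of group actions, generic
isotriviality, and linearization}, Transform. Groups 19 (2014), 779--792.

\bibitem[Ku]{Ku} F.~Kutzschebauch, {\em Manifolds with infinite dimensional
group of holomorphic automorphisms and the Linearization Problem},
arXiv:1903.00970.

\bibitem[KLS1]{KLS1} F.~Kutzschebauch, F.~L\'arusson, G.~W.~Schwarz,
{\em Sufficient conditions for holomorphic linearisation}, Transform. Groups 22
(2017), 475--485.

\bibitem[KLS2]{KLS2} F.~Kutzschebauch, F.~L\'arusson, G.~W.~Schwarz,
{\em Equivariant Oka theory: survey of recent progress}, Complex Anal. Synerg. 8
(2022).

\bibitem[KL]{KL} F.~Kutzschebauch, S.~Lodin, {\em Holomorphic families of
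nonequivalent embeddings and of holomorphic group actions on affine space},
Duke Math. J. 162 (2013), 49--94.

\bibitem[KS]{KS} F.~Kutzschebauch, G.~W.~Schwarz, {\em A characterization of
linearizability for holomorphic $\C^*$-actions}, Int. Math. Res. Not. (2022).

\bibitem[L]{L} D.~Luna, {\em Slices \'etales}, Bull. Soc. Math. France,
M\'em. 33 (1973), 81--105.

\bibitem[MMP]{MMP} M.~Masuda, L.~Moser-Jauslin, T.~Petrie, {\em Equivariant
algebraic vector bundles over representations of reductive groups:
applications}, Proc. Nat. Acad. Sci. U.S.A. 88 (1991), 9065--9066.

\bibitem[S1]{S1} G.~W.~Schwarz, {\em Exotic algebraic group actions},
C. R. Acad. Sci. Paris S\'er. I Math. 309 (1989), 89--94.

\bibitem[S2]{S2} G.~W.~Schwarz, {\em Quotients, automorphisms and differential
operators}, J. London Math. Soc. 89 (2014), 169--193.

\bibitem[Sn]{Sn} D.~M.~Snow, {\em Reductive group actions on Stein spaces},
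Math. Ann. 259 (1982), 79--97.

\end{thebibliography}
\end{document}
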